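\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Bilipschitz coordinates]{CAT($\kappa$) manifolds with spherical links are Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a locally compact space with an upper curvature bound has local
bilipschitz coordinates if and only if its iterated spaces of directions are
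homotopy spheres. In particular, such coordinates exist whenever the space is a
topological manifold of dimension at most four.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A metric space is a \emph{Lipschitz $n$-manifold} if it is locally bilipschitz
equivalent to $\R^n$. The \emph{bilipschitz parametrization problem} asks how to
recognize such spaces intrinsically; see \cite{Hei} for a survey. Good topology
and a good measure do not suffice, even in dimension three \cite{Sem}. We solve
the problem for spaces with curvature bounded above in the sense of Alexandrov.

Lytchak and Nagano \cite{LN2} have determined which of these spaces are
topological manifolds. In dimension two, such manifolds have bounded integral
curvature, and bilipschitz coordinates come from the work of Bonk and Lang
\cite{BL}. From dimension five on, double suspensions give counterexamples, by
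an observation of Siebenmann and Sullivan \cite{SS}. In dimensions three and
four, coordinates have been available only outside a closed set of codimension
two \cite{LN1}, \cite[Section 3.4]{LNS}. We settle these two dimensions:

\begin{thm}\label{thm_four}
Let $X$ be a space with an upper curvature bound. If $X$ is a topological
manifold of dimension at most $4$, then $X$ is a Lipschitz manifold.
\end{thm}

This is a case of a characterization valid in all dimensions. The \emph{links}
of $X$ of order one are its spaces of directions. The links of order $j+1$ are
the spaces of directions of the links of order $j$.

\begin{thm}\label{thm_main}
A locally compact space with an upper curvature bound is a Lipschitz
$n$-manifold, $n\geq1$, if and only if, for $1\leq j\leq n$, all of its links of
order $j$ are homotopy equivalent to $\Sph^{n-j}$.
\end{thm}

The necessity is the argument of \cite{SS}. The sufficiency is new.

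\subsection{Related statements: homology manifolds}
With no assumption on the links, the codimension two mentioned above improves to
four.

\begin{thm}\label{thm_codim}
A homology $n$-manifold with an upper curvature bound is a Lipschitz manifold
outside a closed set of Hausdorff dimension at most $n-4$.
\end{thm}

Consider the product of $\R^{n-4}$ and the cone over a CAT(1) Poincar\'e sphere.
By Theorem~\ref{thm_main}, it has no bilipschitz coordinates along $\R^{n-4}$.
For $n\geq5$ it is a topological manifold \cite{Can}. Thus
Theorems~\ref{thm_four} and~\ref{thm_codim} are sharp.

\subsection{Related statements: stability and finiteness}
Our coordinates come with uniform constants. As a consequence, the
homeomorphisms in the stability theorem \cite[Theorem 1.3]{LN2} can be made
uniformly bilipschitz.

\begin{thm}\label{thm_stab}
Let compact, geodesic CAT($\kappa$) Lipschitz $n$-manifolds $X_i$ converge to a
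compact space $X$. Then, for some $L$ and all large $i$, there are
$L$-bilipschitz homeomorphisms $X\to X_i$ which converge to the identity.
\end{thm}

\begin{cor}\label{cor_fin}
Given $n,\kappa,r,V$, there are a number $L$ and finitely many closed Riemannian
manifolds with the following property. Every closed connected Riemannian
$n$-manifold with sectional curvature at most $\kappa$, injectivity radius at
least $r>0$ and volume at most $V$ is $L$-bilipschitz homeomorphic to one of them.
\end{cor}

Finiteness up to homeomorphism goes back to \cite{GPW}. For $n\neq4$ it yields
finiteness up to bilipschitz homeomorphism by \cite{Sul}, but no bound on $L$.
For $n=4$, homeomorphic manifolds need not be bilipschitz equivalent \cite{DS}.
The analog of Theorem~\ref{thm_stab} for lower curvature bounds was announced by
Perelman, see \cite{Kap}.

\subsection{Related statements: global coordinates}
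Uniformity at large scales gives the next result. It covers all Hadamard
manifolds, and all CAT(0) manifolds of dimension at most four.

\begin{thm}\label{thm_global}
Let $X$ be a CAT(0) Lipschitz $n$-manifold and $p\in X$. If
$\mathcal H^n(B_r(p))\leq\theta r^n$ for all large $r$, then $X$ is
$L$-bilipschitz homeomorphic to $\R^n$, where $L$ depends only on $n$ and
$\theta$. If $X$ is quasi-isometric to $\R^n$, then it is bilipschitz
homeomorphic to $\R^n$.
\end{thm}

For surfaces, see again \cite{BL}. The almost Euclidean case is studied in
\cite{Nag}, and the topology of CAT(0) spaces quasi-isometric to $\R^n$ in
\cite{CS}.

\subsection{Comment on strategy and technique}
Our use of slicing follows the proof by Lytchak, Nagano and Stadler that CAT(0)
4-manifolds are Euclidean \cite{LNS}. They extend strainer maps \cite{BGP,LN1}
by one more coordinate and control the resulting slices by blowing up. For
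instance, near a point $z$ they adjoin to the strainer $d_z$ the distance from a
remote point, which does not strain. In the limit this distance becomes a
Busemann function, and the question at $z$ itself becomes a question about a
hemisphere in the space of directions.

We use such an additional coordinate twice. First, near a product of $\R^k$ and
a cone, we adjoin to a strainer map the distance from an approximate axis. This
gives a bilipschitz product structure outside a tube of variable radius.
Secondly, cross sections of this tube blow up to CAT(0) Lipschitz manifolds, and
we must know that these are standard. In dimension four this does not follow
from topology. We prove it by an analysis resembling that of \cite{LNS}, with
bilipschitz isotopies in place of homotopies.

The other borrowed ideas are Sullivan's theory of Lipschitz homeomorphisms
\cite{Sul}, Perelman's way of gluing charts \cite{Kap}, and a stopping radius
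modeled on the neck regions of \cite{CJN}.

\section{Preliminaries}

\subsection{Metric spaces}
We write $|xy|$ for distances, $d_x$ and $d_A$ for distance functions, and
$B_r(x)$, $\bar B_r(x)$, $B_r(A)$ for balls and neighborhoods. Convergence of
spaces means (pointed) Gromov--Hausdorff convergence. A \emph{cone} is the
Euclidean cone $K=C(\Si)$ over a compact CAT(1) space, pointed at its vertex
$o$. We put $|v|=|ov|$ and $K_{<t}=\{|v|<t\}$, and similarly for other
inequalities. The \emph{axis} of $\R^k\times K$ is $\R^k\times\{o\}$, and $\pr$
is the projection to $\R^k$. A map is \emph{over $\R^k$} if it commutes with
given maps to $\R^k$.

An \emph{$L$-embedding} is an open embedding which is locally $L$-bilipschitz.
We use the following elementary facts about open subsets of locally compact
geodesic spaces.

\begin{enumerate}
\item[(E1)] Let an $L$-embedding $\phi$ be defined on a compact ball
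$\bar B_r(x)$. Lifting geodesics shows that its image contains
$B_{r/L}(\phi(x))$ and that $\phi$ is $L$-bilipschitz on $B_{r/2L^2}(x)$. Hence
bounded sequences of $L$-embeddings $\phi_i$ between converging spaces
subconverge to $L$-embeddings. Points converging into the image of the limit lie
in the image of $\phi_i$ for large $i$.
\item[(E2)] A homeomorphism which is $L$-bilipschitz on a closed set, and
locally $L$-bilipschitz on its complement, is locally $L$-bilipschitz.
\item[(E3)] Let $A$ be a compact subset of an open set $U$, and let $h$ be
sufficiently close to the inclusion of $U$. If $h$ is an open embedding, then
$A\subset h(U)$. If $h$ is injective on each member of a fixed open cover of
$A$, then it is injective on $A$.
\end{enumerate}

A space is \emph{$N$-doubling} if among any $N+1$ points the largest distance is
at least four times the smallest. This property passes to subspaces, rescalings
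and limits.

\subsection{Spaces with an upper curvature bound}\label{subsec_cba}
We refer to \cite{BH} for the basics and recall some results from
\cite[Section 5]{LN1} and \cite[Section 3]{LN2}. A locally compact space $X$
with an upper curvature bound is a homology $n$-manifold if and only if every
space of directions $\Si_xX$ has the homology of $\Sph^{n-1}$. In this case,
geodesics are locally extendable and $X$ is locally doubling. Moreover, $\Si_xX$
is a compact CAT(1) homology $(n-1)$-manifold, and $T_xX=C(\Si_xX)$ is the limit
of the rescalings of $(X,x)$. Locally compact limits of CAT($\kappa$) homology
$n$-manifolds are homology $n$-manifolds.

Let $\M(n,m)$ be the class of homology $n$-manifolds with an upper curvature
bound in which all links of dimension less than $m$ are homotopy spheres.
Homology manifolds of dimension at most two are manifolds, so the condition on
the links is automatic for $m\leq3$.

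Links of a space $Y$ are also links of $\R^k\times Y$. The tangent cone of
$\R^k\times C(\Si)$ at a point $(u,v)$ off the axis is $\R^{k+1}\times T_\si\Si$,
where $\si=v/|v|$.

\begin{lem}[compare \cite{SS}]\label{lem_easy}
A Lipschitz $n$-manifold with an upper curvature bound belongs to $\M(n,n)$.
\end{lem}

\begin{proof}
Let $\Si$ be a link of dimension $n-j-1\geq2$. Blowing up a chart repeatedly, we
get a bilipschitz homeomorphism $\R^j\times C(\Si)\to\R^n$. Let $A$ be the image
of the axis. For a Lipschitz disc $D$ in $\R^n$, the set of differences $A-D$
has measure zero, since $j+2<n$. So arbitrarily small translates of $D$ miss
$A$. Hence $\R^n\setminus A$, which is homotopy equivalent to $\Si$, is simply
connected. A simply connected ANR with the homology of a sphere is a homotopy
sphere.
\end{proof}

\section{Lipschitz topology}

\subsection{Cones over homotopy spheres}
We use the topological Poincar\'e conjecture in all dimensions, together with
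the following theorem.

\begin{thm}[{\cite{Sul}; \cite[Section 4]{TV}}]\label{thm_sul}
A homeomorphism between closed Lipschitz manifolds of dimension different from
$4$ is a uniform limit of bilipschitz homeomorphisms.
\end{thm}

\begin{lem}\label{lem_cone}
Let $\Si$ be a closed CAT(1) Lipschitz manifold homotopy equivalent to
$\Sph^{m-1}$. Then there is a bilipschitz homeomorphism $J:C(\Si)\to\R^m$ with
$J(o)=0$. Given a neighborhood $W$ of a point $\xi\in\Si$, we can arrange that
$J(C(W'))\subset O\subset J(C(W))$ for some neighborhood $W'$ of $\xi$ and some
closed convex round cone $O$.
\end{lem}

\begin{proof}
Choose a homeomorphism $f:\Si\to\Sph^{m-1}$. For $m\neq5$ we take $f$
bilipschitz and let $J$ be the cone over $f$. For $m=5$, divide both punctured
cones by the dilation with factor $2$. The quotients are closed Lipschitz
5-manifolds. Approximate the homeomorphism induced by $f$ by a bilipschitz one
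and take the lift $J$ close to the cone over $f$. It commutes with the dilation,
hence extends to a bilipschitz map of the cones. In both cases, let $O$ be the
cone over a small ball around $f(\xi)$.
\end{proof}

\subsection{Deformation of embeddings}
Let $P\subset\R^k$ and $U\subset M$ be open. An \emph{$L$-family} is an
$L$-embedding $P\times U\to P\times M$ of the form $(u,y)\mapsto(u,h_u(y))$. It
is \emph{$\delta$-small} if it moves points by at most $\delta$. We also allow
an additional parameter $t\in[0,1]$.

The next result is Sullivan's version \cite{Sul} of the theorem of Edwards and
Kirby \cite{EK}; see also \cite{SS,TV,Ala}. We need uniform constants and
parameters at the same time, so we include the argument.

\begin{prop}\label{prop_def}
Let $M$ be a Lipschitz manifold, let $A\subset U\subset M$ with $A$ compact and
$U$ open, and let $r>0$. For every sufficiently small $L$-family $h$ on $U$
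there is an $L'$-family of homeomorphisms $g_{u,t}$ of $M$ such that
$g_{u,0}=\id$, $g_{u,1}=h_u$ on $A$, and
\[\supp g_{u,t}\subset B_r(A)\cap B_r(\supp h_u).\]
The constant $L'$ depends only on $L,M,U,A,r$. The family $g$ is as small as we
wish if $h$ is small enough, and the smallness conditions do not depend on $L$
or $P$.
\end{prop}

\begin{proof}
Suppose the claim holds for $A_2$ and for a compact neighborhood of $A_1$. Apply
it to the latter set to get $g$. Then apply it to $A_2$ and $g_{u,1}^{-1}h_u$,
with a much smaller $r$, to get $g'$. The support of $g'$ misses $A_1$, so $gg'$
works for $A_1\cup A_2$. Thus we may assume $M=\R^m$.

Cover $A$ by a cubical complex of mesh much smaller than $r$, and treat its
faces by increasing dimension. After composing with the inverses of the maps
already found, $h$ is the identity on a fixed neighborhood of the
$(j-1)$-skeleton. Choose disjoint thin handles around the remaining parts of the
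$j$-faces. Identify each of them smoothly with $\R^l\times\R^j\ni(x,v)$, so that
the face is $\{x=0\}$ and $h$ is the identity for $|v|\geq1$. It suffices to
find small homeomorphisms $g_u$ of the handle, supported in a fixed ball and
equal to $h_u$ on a fixed neighborhood of $\{x=0\}$, with $g_u=\id$ whenever
$h_u$ is the identity on the handle. The isotopy is then
$g_{u,t}(w)=t\,g_u(w/t)$. For $l=0$ take $g=h$.

For $l\geq1$ there is a closed hyperbolic $l$-manifold $Q$, a circle if $l=1$,
with an immersion $\alpha:Q\setminus\{q\}\to\R^l$ \cite{Sul}. Let $\pi:B^l\to Q$
be the covering by the Poincar\'e ball. We may assume $\alpha\pi=\id$ near $0$.
Lift $h_u$ through $\alpha\times\id$ outside a small disc around $q$, and extend
the lift $f$ by the identity for $|v|\geq1$. In a chart $\R^l\times\R^j\ni w$
around $\{q\}\times\R^j$, the map $f$ is defined outside a ball. Say it is
defined for $s>-10$, where $s=\log|w|+\text{const}$.

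We fill in the ball by wrapping, as in \cite{Sie}. Let $T$ be the dilation
$s\mapsto s+4$. Let $\omega$ be a radial bilipschitz homeomorphism equal to $T$
for $s\leq-3$ and to the identity for $s\geq3$. The small embedding
\[f^\#=f\circ(\omega f^{-1}\omega^{-1})\circ(TfT^{-1})\]
equals $f$ near $s=0$ and $TfT^{-1}$ near $s=4$. For $i\geq1$, replace $f$ by
$T^{-i}f^\#T^i$ on $\{-4i\leq s\leq4-4i\}$, and fix the origin. By (E2) and
(E3), we obtain a small, uniformly bilipschitz family of homeomorphisms of
$Q\times\R^j$. It is supported in a fixed set $\{|v|\leq R\}$.

Take its small lift to $B^l\times\R^j$ and conjugate by
$E(x,v)=(x,\nu(x)v)$. Here $\nu>0$ is smooth, equals $1$ near $0$, and equals
$1-|x|^2$ near $\partial B^l$. On $\{|v|\leq R+1\}$, the map $E$ takes the
hyperbolic product metric to the Euclidean one with local scaling factor
comparable to $\nu(x)$. This factor changes by a bounded ratio over bounded
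hyperbolic distances. Hence the conjugate is a small family, uniformly
bilipschitz in the Euclidean metric, and its displacement tends to $0$ at
$\partial B^l$. By (E2), its extension by the identity is the required family.
\end{proof}

\begin{cor}\label{cor_def}
Let $F:Z\to\R^k$ be locally bilipschitz equivalent, over $\R^k$, to
$\pr:\R^k\times\R^m\to\R^k$. Let $h_i$ be $L$-embeddings over $\R^k$ of a
neighborhood of a compact set $A\subset Z$ into $Z$, converging to the
inclusion. Then, for large $i$, the map $h_i$ agrees on $A$ with a homeomorphism
$g_i$ of $Z$ over $\R^k$. The $g_i$ are $L'$-embeddings, for one $L'$, and
converge to the identity.
\end{cor}

\begin{proof}
If $A$ is a product set in a chart, use $g_{u,\chi(u)}$ with a cutoff function
$\chi$. Pass to finite unions as at the beginning of the previous proof.
\end{proof}

\subsection{Patching trivializations}
Let $\mu:\R^k\to\R$ be $\frac1{10}$-Lipschitz and positive on an open set
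$\Omega$. Put $B_w=B_{\mu(w)}(w)$. Let $G:E\to\R^k$ be a map, and for every
$w\in\Omega$ let $\phi_w:B_w\times M\to G^{-1}(B_w)$ be a bijection over $\R^k$.

\begin{lem}\label{lem_patch}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is a closed Lipschitz manifold. After distances in $B_w$ are
divided by $\mu(w)$, the maps $\phi_w^{-1}\phi_{w'}$ are $\delta$-small
$L$-families, for a sufficiently small $\delta=\delta(M,k)$.
\item[(b)] $M=K_{<t}$ for a cone $K$. The maps $\phi_w^{-1}\phi_{w'}$ are
$L$-families supported in $\{(u,v):|v|\leq\Lambda\mu(u)\}$, where $\Lambda\mu<t$
on all $B_w$.
\end{enumerate}
Then there is a bijection $\Omega\times M\to G^{-1}(\Omega)$ which, locally over
$\Omega$, has the form $\phi_w\circ g$. Here $g$ is an $L'$-family of
homeomorphisms, with the rescaled parameter in case (a), and with the same
support condition in case (b). The constant $L'$ depends only on
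$L,M,k,\Lambda$.
\end{lem}

\begin{proof}
Choose a maximal collection $B_\alpha$ of these balls such that the concentric
balls $\frac1{10}B_\alpha$ are disjoint. The balls $\frac12B_\alpha$ cover
$\Omega$. Neighboring balls have comparable radii, so the $B_\alpha$ fall into
$N=N(k)$ classes of disjoint balls. Put $s_j=1-j/2N$, and let $U_j$ be the union
of the balls $s_jB_\alpha$ of class at most $j$.

We construct bijections $\Psi_j$ over $U_j$, starting with the $\phi_\alpha$ of
class one. Let $V$ be the union of the balls $s_jB_\beta$ of class less than
$j$. Over $V$ we keep $\Psi_j=\Psi_{j-1}$. For $\alpha$ of class $j$, consider
$h=\phi_\alpha^{-1}\Psi_{j-1}$ over $B_\alpha\cap U_{j-1}$. Join the identity to
$h_u$ by an isotopy $g_{u,t}$. In case (a) we use Proposition~\ref{prop_def}
with $A=M$. In case (b) we use $t\,h_u(v/t)$, whose speed is bounded by a
constant times $\mu(u)$. The function
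\[\chi=\max\{0,\,1-8N\,d_V/\mu(w_\alpha)\}\]
on $B_\alpha$ is supported in $U_{j-1}$. Put
$\Psi_j=\phi_\alpha\circ g_{u,\chi(u)}$ over $s_jB_\alpha$. There are only $N$
steps, so the constants, and in case (a) the smallness, remain under control.
\end{proof}

\section{Strainer maps}

\subsection{Almost affine maps}
We need strainer maps whose coordinates may be distances from non-convex sets.
We therefore define them by their behavior along geodesics. A function is
\emph{$\eps$-affine} on a ball if, along each geodesic in the ball, its
difference quotients lie in an interval of length $\eps$.

A \emph{triple} $(X,p,F)$ consists of a pointed homology $n$-manifold with an
upper curvature bound and a map $F:X\to\R^k$ with $1$-Lipschitz coordinates. The
case $k=0$ is allowed. The \emph{triple at $(x,r)$} is
$(r^{-1}X,\,x,\,r^{-1}(F-F(x)))$.

\begin{defn}
Let $Y$ be a pointed proper CAT(0) space. A triple is \emph{$\eps$-close to
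$\R^k\times Y$} if the following holds for some $0<\delta\leq\min\{\eps,1\}$.
The ball $\bar B_{1/\delta}(p)$ is compact and CAT($\delta^3$), and the
coordinates of $F$ are $\delta$-affine on it. Moreover, it has a pointed
$\delta$-approximation to the corresponding ball in $\R^k\times Y$, under which
$F$ and $\pr$ differ by at most $\delta$.

Triples \emph{converge to $\R^k\times Y$} if they are $\eps_i$-close to it with
$\eps_i\to0$.
\end{defn}

Suppose that $X_i\to X$ and $F_i\to F$. We say that the maps $F_i$ \emph{strain
at $x\in X$ with cone $K$} if, for every $\eps$, all sufficiently small $r$ and
all $x_i\to x$, the triples at $(x_i,r)$ are eventually $\eps$-close to
$\R^k\times K$. If triples converge to $\R^k\times Y$, then they strain at every
point $(u,y)$ with cone $T_yY$.

\begin{lem}\label{lem_affine}
Let triples $(X_i,p_i,F_i)$ converge, and let $x_i\to x$. Let $\mathcal F_i$ be
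uniformly bounded families of convex $1$-Lipschitz functions on $B_{2r}(x_i)$.
Suppose that along each geodesic in $B_{2r}(x)$ the difference quotients of all
subsequential limits of these functions lie in one interval of length $\eps$.
Then $\inf\mathcal F_i$ is $2\eps$-affine on $B_r(x_i)$ for large $i$.
\end{lem}

\begin{proof}
Extend a geodesic in $B_r(x_i)$ by $r/2$ at both ends. The difference quotients
of a convex function on the original geodesic lie between those on the two added
segments. The latter pass to the limit. So, for large $i$, the difference
quotients of all members of $\mathcal F_i$ lie in one interval of length
$2\eps$. Those of the infimum lie in the same interval.
\end{proof}

\begin{cor}\label{cor_add}
If triples converge to $\R^k\times(\R\times Y)$, then a coordinate can be added
so that they converge to $\R^{k+1}\times Y$.
\end{cor}

\begin{proof}
Add $d_{q_i}-|q_ip_i|$, where $q_i$ tends sufficiently slowly to $-\infty$ along
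the factor $\R$. These functions converge to the affine coordinate of that
factor, and Lemma~\ref{lem_affine} applies.
\end{proof}

\subsection{Blowing up}
For pointed proper spaces, write $(Y,y)\succeq(Y',y')$ if there is a surjective
$1$-Lipschitz map $Y\to Y'$ preserving the distance to the base point. This
relation is transitive and closed under limits. The spaces below a given one
form a compact set. A $1$-Lipschitz surjection of a compact space onto itself is
an isometry, so $\succeq$ is a partial order on pointed isometry classes.

The \emph{contraction towards $x$ with ratio $r\leq1$} sends $y$ to the point at
distance $r|xy|$ from $x$ on the geodesic $xy$. In a proper, geodesically
complete CAT(0) space it shows that $(Y,y)\succeq(r^{-1}Y,y)$. If $Y=K$ is a
cone, then $(K,rv)\succeq(K,v)$. Letting $r\to0$, we get
\begin{equation}\label{eq_order}
(Y,y)\succeq(T_yY,o)\qquad\text{and}\qquad(K,o)\succeq(K,v).
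\end{equation}

\begin{lem}\label{lem_blow}
Let triples converge to $\R^k\times Y$. Let $x_i\to(u,y)$ and $0<r_i\leq1$. Then
the triples at $(x_i,r_i)$ subconverge to a product $\R^k\times Y'$ with
$(Y,y)\succeq(Y',y')$. The contractions towards $x_i$ with ratio $r_i$
subconverge to the product of a translation and a map realizing this relation.
\end{lem}

\begin{proof}
As maps to $r_i^{-1}X_i$, the contractions are $(1+o(1))$-Lipschitz on bounded
sets. They send balls around $x_i$ onto balls of the same radius, since
geodesics extend. Hence the rescaled spaces subconverge to a proper CAT(0) space
$Z$, and the contractions to a $1$-Lipschitz surjection $c:\R^k\times Y\to Z$.
The rescaled maps $F_i$ subconverge to a map $G$. Since $F_i$ is $o(1)$-affine,
$G\circ c=\pr-u$.

The coordinate $G_j$ is $1$-Lipschitz. Therefore $c$ sends the lines in the
$j$-th coordinate direction to geodesic lines. These are parallel and cover $Z$,
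so they split off a factor $\R$ \cite[Theorem II.2.14]{BH}. As $G_j$ grows with
unit speed along them, it is the coordinate of this factor. The lines of the
other directions lie in level sets of $G_j$. Hence $Z=\R^k\times Y'$, $G=\pr$,
and $c$ is a product map.
\end{proof}

\begin{cor}\label{cor_open}
Let triples $(X_i,p_i,F_i)$ converge to $\R^k\times Y$, and let $i$ be large. If
$x\in B_{10}(p_i)$ and $|u-F_i(x)|\leq1$, then some $x'\in F_i^{-1}(u)$ satisfies
$|xx'|\leq4|u-F_i(x)|$. If $k=n$, then $F_i$ is a $2\sqrt n$-embedding on
$B_{1/2}(p_i)$.
\end{cor}

\begin{proof}
Put $r=|u-F_i(x)|$. For large $i$ there is $x'$ with $|xx'|\leq2r$ and
$|u-F_i(x')|\leq r/2$, even for $x\in B_{20}(p_i)$. Otherwise
Lemma~\ref{lem_blow}, applied at $(x,r)$, gives a contradiction. Iteration proves
the first claim. If $k=n$, then every $Y'$ in Lemma~\ref{lem_blow} is a point, by
dimension. Blowing up at $(x,|xx'|)$ shows $|F_i(x)-F_i(x')|\geq|xx'|/2$.
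\end{proof}

\subsection{Charts}
Fix $n$ and $k$, and put $m=n-k$. An \emph{$L$-chart} of a triple is an
$L$-embedding $\chi:B_{1/L}(p)\to\R^k\times\R^m$ with $\pr\circ\chi=F$. A cone
$K$ is \emph{good} if there are $\eps$ and $L$ such that every triple with
$X\in\M(n,m)$ which is $\eps$-close to $\R^k\times K$ has an $L$-chart.
Otherwise $K$ is \emph{bad}. By definition, the good cones form an open set. All
results of the introduction will follow from:

\begin{thm}\label{thm_good}
For all $n\geq k\geq0$, every cone is good.
\end{thm}

We denote by $(T_m)$ this statement for all pairs with $n-k=m$.
Corollary~\ref{cor_open} proves $(T_0)$. Taking $k=0$ and rescaling at a point,
we see that
\begin{equation}\label{eq_lip}
(T_m)\ \text{implies that all members of }\M(m,m)\text{ are Lipschitz manifolds.}
\end{equation}

\begin{lem}\label{lem_glue}
Let $X_i\in\M(n,m)$ converge to $X$, and let $F_i\to F$. Suppose that the $F_i$
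strain with a good cone at every point of an open set $U\subset X$. Then the
fibers of $F|_U$ are Lipschitz $m$-manifolds. For compact $A\subset U$ there are
$L$ and, along a subsequence, $L$-embeddings $\phi_i$ of a fixed neighborhood of
$A$ into $X_i$, which converge to the inclusion and satisfy $F_i\circ\phi_i=F$.
\end{lem}

\begin{proof}
Let $x_i\to x\in U$. For some $r$ and $L$, we have $L$-embeddings
$\chi_i:B_r(x_i)\to\R^k\times\R^m$ over $\R^k$. By (E1), after translations, they
subconverge to such a map $\chi$ on $B_r(x)$. This proves the first claim. The
maps $\chi_i^{-1}\chi$ prove the second one near $x$.

Suppose that we have $\phi_i$ and $\phi_i'$ on open sets containing compact
neighborhoods $N$ of $A$ and $N'$ of $A'$. Corollary~\ref{cor_def} gives $g_i$
equal to $(\phi_i')^{-1}\phi_i$ on $N\cap N'$. The maps $\phi_i$ on $N$ and
$\phi_i'g_i$ on $N'$ fit together. The result converges to the inclusion, so it
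is injective near $A\cup A'$ for large $i$. Finitely many such steps finish the
proof.
\end{proof}

\section{Extended strainer maps}\label{sec_ext}

\subsection{The additional coordinate}
Let triples $(X_i,p_i,F_i)$ converge to $C=\R^k\times K$, where $K=C(\Si)$.

\begin{lem}\label{lem_ext}
Let $A_i\subset X_i$ converge to a subset of the axis which is a neighborhood of
$(u,o)$ in the axis. Then the maps $(F_i,d_{A_i})$ strain at every point $(u,v)$,
$v\neq o$, with cone $T_\si\Si$, where $\si=v/|v|$.
\end{lem}

\begin{proof}
Near $(u,v)$, the functions $d_{A_i}$ converge to the distance from the axis. By
the description of tangent cones in Section~\ref{subsec_cba}, we only need to
show that they are almost affine on small balls. Let $x_i\to(u,v)$ and
$r\ll|v|$. On $B_r(x_i)$, the function $d_{A_i}$ is an infimum of convex functions
$d_a$ whose limits have the form $d_{(u',o)}$ with $|u'-u|\leq r$. Along a
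geodesic of $C$, the square of $d_{(u',o)}$ has second derivative $2$. Its first
derivative is $2$-Lipschitz in $u'$. Thus Lemma~\ref{lem_affine} applies with
$\eps=O(r/|v|)$.
\end{proof}

An \emph{$\eps$-core} in $X_i$ consists of a $1$-Lipschitz function
$\tau:\bar B_3(0)\to[0,\eps]$ on the ball in $\R^k$, and of points
$a(u)\in F_i^{-1}(u)\cap B_6(p_i)$ for $|u|\leq3$. We require that the triple at
$(a(u),s)$ is $\eps$-close to $C$ whenever $\tau(u)<s\leq1$. No continuity of $a$
is assumed. We denote by $\rho$ the distance from the image of $a$.

\subsection{Structural results}
The proof of Theorem~\ref{thm_good} rests on two propositions, which will be
proved in Section~\ref{sec_last}. In both we assume $m\geq1$ and $(T_l)$ for all
$l<m$. The first one trivializes the extended map $(F_i,\rho)$ outside the tube
of radius $\tau$.

\begin{prop}\label{prop_neck}
Suppose that $X_i\in\M(n,m)$, $m=n-k$, and that $K$ has no factor $\R$. Then there
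are $\eps$ and $L$ such that the following holds for all large $i$ and every
$\eps$-core in $X_i$.
\begin{enumerate}
\item $|p_i\,a(u)|\leq|u|+\frac1{10}$ and $|a(u)\,a(u')|\leq2(|u-u'|+\tau(u))$.
\item There is an $L$-embedding $\Psi$ of
$\{(u,v)\in C:|u|<2,\ \tau(u)<|v|<\frac12\}$ onto
$\{|F_i|<2,\ \tau\circ F_i<\rho<\frac12\}$ with
$(F_i,\rho)\circ\Psi(u,v)=(u,|v|)$.
\end{enumerate}
\end{prop}

Applying (1) to an almost nearest point of the core, we get
\begin{equation}\label{eq_near}
|x\,a(u)|\leq(1+2\sqrt k)\,\rho(x)+2\tau(u)\qquad\text{if }u=F_i(x),\ |u|\leq3.
\end{equation}
The second proposition will fill the tube.

\begin{prop}\label{prop_fill}
Let $Y$ be a CAT(0) Lipschitz $m$-manifold with a proper continuous function
$\rho:Y\to[0,\infty)$. Let $K$ be a cone and $e:K_{>2}\to\{\rho>2\}$ a locally
bilipschitz homeomorphism with $\rho(e(v))=|v|$. Then some locally bilipschitz
homeomorphism $K\to Y$ agrees with $e$ outside a compact set.
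\end{prop}

\section{Proof of the Main Theorem}

\subsection{A minimal bad cone}
We prove $(T_m)$ by induction. Assume $(T_l)$ for $l<m$, and suppose that there
is a bad cone for some $n-k=m\geq1$. The bad cones below it form a compact set.
By Zorn's lemma, there is a bad cone $K=C(\Si)$ which is minimal with respect to
$\succeq$. Fix triples $(X_i,p_i,F_i)$ converging to $C=\R^k\times K$, with
$X_i\in\M(n,m)$, such that the $i$-th one has no $i$-chart. By
Corollary~\ref{cor_add} and $(T_{m-1})$, the cone $K$ has no factor $\R$.

\begin{lem}\label{lem_sand}
Let $x_i\in B_{10}(p_i)$ and $r_i\leq s_i\leq1$. If, along a subsequence, the
triples at $(x_i,r_i)$ converge to $C$, then so do the triples at $(x_i,s_i)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem_blow} and \eqref{eq_order}, every limit $\R^k\times Y$ of the
latter satisfies $(K,o)\succeq(Y,y)\succeq(K,o)$.
\end{proof}

Let $\eps$ be as in Proposition~\ref{prop_neck}. For $\eta>0$, define
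\[\tau(u)=\inf\,\{\,r+|F_i(x)-u|\,\},\]
where the infimum runs over all $(x,r)\in B_5(p_i)\times(0,1]$ at which the
triple is $\eta$-close to $C$. The function $\tau$ is $1$-Lipschitz. For fixed
$\eta$ it tends to $0$ uniformly on $\bar B_3(0)$ as $i\to\infty$, as we see by
taking $x$ close to the axis.

\begin{lem}
There is $\eta>0$ such that, for all large $i$, the function $\tau$ belongs to an
$\eps$-core.
\end{lem}

\begin{proof}
Otherwise we find $\eta_j\to0$, $i_j\to\infty$ and points $u_j$ for which no
$a(u_j)$ exists. We may assume $\tau_j:=\tau(u_j)\to0$.

Suppose that $\tau_j>0$. Choose $(x_j,r_j)$ as in the definition of $\tau$, with
$r_j+|F(x_j)-u_j|\leq2\tau_j$. By Lemma~\ref{lem_sand}, the triples at
$(x_j,2\tau_j)$ converge to $C$. By Corollary~\ref{cor_open}, there are points
$a_j\in F^{-1}(u_j)$ which at this scale subconverge to a point of the axis. So
the triples at $(a_j,\tau_j)$ converge to $C$. By Lemma~\ref{lem_sand}, the same
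holds at $(a_j,s_j)$ for any $\tau_j<s_j\leq1$. Thus $a(u_j)=a_j$ works for large
$j$.

Suppose that $\tau_j=0$. Let $a_j\in F^{-1}(u_j)$ be an accumulation point of the
points $x$ in a minimizing sequence. Given any $0<s_j\leq1$, choose $(x_j,r_j)$ in
that sequence with $r_j+|x_ja_j|\leq s_j/j$. By Lemma~\ref{lem_sand}, the triples
at $(x_j,s_j)$, and hence at $(a_j,s_j)$, converge to $C$. Again $a(u_j)=a_j$
works.
\end{proof}

We fix this $\eta$, these cores, and the maps $\Psi$ from
Proposition~\ref{prop_neck}.

\subsection{Filling the tube}

\begin{lem}\label{lem_tube}
There is $\Lambda\geq10$ with the following property, for all large $i$. Let
$|w|<1$, $\tau(w)>0$ and $B_w=B_{\tau(w)/\Lambda}(w)$. Then there is a
$\Lambda$-embedding over $\R^k$ of $B_w\times K_{<1/2}$ onto
$\{F_i\in B_w,\ \rho<\frac12\}$ which equals $\Psi$ for $|v|\geq\Lambda\tau(w)$.
\end{lem}

\begin{proof}
Suppose that this fails for $\Lambda=j$ at $w_j$ in $X_{i_j}$, with
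$i_j\to\infty$. Put $\tau_j=\tau(w_j)$. By Lemma~\ref{lem_blow}, we may assume
that the triples at $(a(w_j),\tau_j)$ converge to some $\R^k\times Y$.

We claim that every cone $T_yY$ is good. Choose $x_j$ converging to $(0,y)$ at
this scale. Lemma~\ref{lem_blow} and \eqref{eq_order} give
$(K,o)\succeq(Y,y)\succeq(T_yY,o)$. If $T_yY$ is bad, then all three spaces are
isometric, by minimality. Then the triples at $(x_j,\tau_j/2)$ converge to $C$.
Since $x_j\in B_5(p_{i_j})$, the definition of $\tau$ yields
$\tau_j\leq\tau_j/2+o(\tau_j)$, which is absurd. This proves the claim. By
Lemma~\ref{lem_glue}, $Y$ is a Lipschitz $m$-manifold.

From now on we translate $w_j$ to $0$ and rescale everything by $1/\tau_j$. Then
$\tau\leq2$ on the unit ball. The functions $\rho$ subconverge to a function
$\rho_\infty$, which is proper on $\bar B_1(0)\times Y$ by \eqref{eq_near}. By
(E1), the maps $\Psi=\Psi_j$ subconverge to an $L$-embedding of
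$\{|u|<1,\ |v|>2\}$ onto $\{|u|<1,\ \rho_\infty>2\}$. Let $e$ be its restriction
to $u=0$. Proposition~\ref{prop_fill} gives $R>2$ and a locally bilipschitz
homeomorphism $\Theta:K\to Y$ equal to $e$ on $K_{\geq R}$.

Apply Lemma~\ref{lem_glue} to $\bar B_1(0)\times\Theta(K_{\leq10R})$ and put
$\theta_j=\phi_j\circ(\id\times\Theta)$. These maps are uniformly bilipschitz.
Over a sufficiently small fixed ball $B_c(0)$, and for large $j$, the family
$\theta_j^{-1}\Psi_j$ is defined on $\{2R<|v|<8R\}$ and is as small as we wish.
Proposition~\ref{prop_def} gives small, uniformly bilipschitz families $g_j$,
supported in $\{3R<|v|<7R\}$ and equal to $\theta_j^{-1}\Psi_j$ on
$\{4R\leq|v|\leq6R\}$.

Over $B_c(0)$, use $\theta_jg_j$ for $|v|<6R$ and $\Psi_j$ for $|v|>4R$. The
resulting map is injective, because it sends $\{|v|\leq4R\}$ into $\{\rho<5R\}$
and $\{|v|\geq6R\}$ into $\{\rho\geq6R\}$. It covers all required points with
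$\rho>4R$. By \eqref{eq_near} and (E1), the points with $\rho\leq4R$ lie in
$\theta_j(B_c(0)\times K_{<5R})$ for large $j$, so they are covered too. Neither
$c$, nor $R$, nor the bilipschitz constant depends on $j$. This contradicts the
choice of $w_j$.
\end{proof}

Apply Lemma~\ref{lem_patch}(b) with $\Omega=\{|u|<1,\ \tau>0\}$ and
$\mu=\tau/\Lambda$. We get a map $\Phi$ on $\Omega\times K_{<1/2}$ which equals
$\Psi$ for $|v|\geq2\Lambda\tau(u)$. Where $\tau(u)=0$, we put $\Phi(u,o)=a(u)$
and $\Phi(u,v)=\Psi(u,v)$ for $v\neq o$. By \eqref{eq_near}, this defines a
bijection over $\R^k$,
\[\Phi:B_1(0)\times K_{<1/2}\to\{|F_i|<1,\ \rho<\tfrac12\}.\]
Outside the closed set $S=\{(u,o):\tau(u)=0\}$ it is an $L'$-embedding, with $L'$
independent of $i$. The numbers $|v|$ and $\rho(\Phi(u,v))$ are either equal or
both at most $2\Lambda\tau(u)$. Together with \eqref{eq_near} and
Proposition~\ref{prop_neck}(1), this shows that $\Phi$ and $\Phi^{-1}$ are
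continuous along $S$ and its image. On $S$, the map $\Phi$ is $2$-Lipschitz and
has the Lipschitz inverse $F_i$. By (E2), $\Phi$ is an $L''$-embedding with $L''$
independent of $i$. Its image contains a ball of fixed radius around $p_i$.

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{thm_good}]
It remains to show that $K$ is bilipschitz equivalent to $\R^m$. Then the maps
$\Phi^{-1}$ provide charts with one constant for all large $i$, contrary to the
choice of the triples.

Fix a large $i$ and blow up $\Phi$ at $(0,o)$. We obtain a bilipschitz
homeomorphism $C\to C(\Si^0)$, where $\Si^0$ is a link of $X_i$. Suppose we have a
bilipschitz homeomorphism $C\to\R^j\times C(\Si^j)$ with $j<k$. By dimension, some
point of the axis of $C$ is not sent to $\R^j\times\{o\}$. Blowing up at this
point, we get such a homeomorphism for $j+1$.

We arrive at a link $\Si^k$ of $X_i$ of dimension $m-1$. Since $X_i\in\M(n,m)$,
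this link and all of its own links are homotopy spheres. By \eqref{eq_lip} and
Lemma~\ref{lem_cone}, $C(\Si^k)$ is bilipschitz equivalent to $\R^m$. Hence $C$ is
a Lipschitz manifold. Now Lemma~\ref{lem_easy} shows that $\Si$ and its links are
homotopy spheres. We apply \eqref{eq_lip} and Lemma~\ref{lem_cone} once more, this
time to $\Si$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_four}, \ref{thm_main} and~\ref{thm_codim}]
The condition in Theorem~\ref{thm_main} says that $X\in\M(n,n)$. So that theorem
follows from Lemma~\ref{lem_easy} and \eqref{eq_lip}.

In a topological manifold of dimension at most four with an upper curvature
bound, all spaces of directions are homeomorphic to spheres
\cite[Theorems 1.1 and 6.4]{LN2}. By induction, so are all links. This gives
Theorem~\ref{thm_four}.

A homology $n$-manifold $X$ with an upper curvature bound lies in $\M(n,3)$, so in
Theorem~\ref{thm_codim} we may assume $n\geq4$. If $T_xX$ splits off $\R^{n-3}$,
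then Corollary~\ref{cor_add} and $(T_3)$ give a chart around $x$. The remaining
points form a set of Hausdorff dimension at most $n-4$ \cite[Theorem 1.6]{LN1}.
The set of points without a chart is a closed subset of $X$ contained in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_stab} and Corollary~\ref{cor_fin}]
Apply Lemma~\ref{lem_glue} with $k=0$ and $A=X$. An $L$-embedding $X\to X_i$ is
onto, and it is $L$-bilipschitz because the spaces are geodesic. The lemma
applies to every subsequence. Hence there are $L$-bilipschitz homeomorphisms
$\psi_i:X\to X_i$, for one $L$ and all large $i$. Along any subsequence on which
$\psi_i\to\psi$, the $L^2$-bilipschitz maps $\psi_i\psi^{-1}$ converge to the
identity. This proves the theorem.

The manifolds in the corollary are CAT($\kappa'$) for
$\kappa'=\max\{\kappa,\pi^2/r^2\}$. Their small balls have a uniform lower volume
bound, so they form a precompact family. If the corollary failed, we could choose
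a convergent sequence of them whose $i$-th member is not $i$-bilipschitz
equivalent to any earlier one. This contradicts the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_global}]
Repeated use of \eqref{eq_order} gives $(X,x)\succeq(\R^n,0)$ for all $x$. So
balls in $X$ have at least the Euclidean volume. Therefore the pointed CAT(0)
Lipschitz $n$-manifolds with $\mathcal H^n(B_r(p))\leq\theta r^n$ for all $r\geq1$
form a precompact family. By Theorem~\ref{thm_good}, applied to the tangent cones
of limits at their base points, all members have $L$-charts for one
$L=L(n,\theta)$.

For large $r$, the space $r^{-1}X$ is a member. Thus we have $L$-embeddings
$B_{r/L}(p)\to\R^n$ sending $p$ to $0$. By (E1), they subconverge, as
$r\to\infty$, to an $L$-embedding of $X$ onto $\R^n$. It is $L$-bilipschitz.

If $X$ is quasi-isometric to $\R^n$, then the sequence $(j^{-1}X,p)$ is precompact
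and the same argument applies.
\end{proof}

\section{Structure of extended strainer maps}\label{sec_last}

Throughout this section we assume $(T_l)$ for $l<m$.

\subsection{The complement of the tube}

\begin{proof}[Proof of Proposition~\ref{prop_neck}]
If $v\neq o$, then $T_vK$ has a factor $\R$, so $(K,v)$ is not isometric to
$(K,o)$. Consequently, if triples converge to $C$, and still do so after a bounded
change of base points, then the new base points approach the axis.

Consider any sequence of $\eps_j$-cores in $X_{i_j}$ with $\eps_j\to0$ and
$i_j\to\infty$. If there is none, there is nothing to prove. By the previous
remark, $a(u)\to(u,o)$ uniformly. This gives the first inequality in (1).

Let $t_j>0$ be bounded, $\tau(u_j)\leq t_j$ and $|u_j-u_j'|=O(t_j)$. Then also
$\tau(u_j')=O(t_j)$. Put $s_j=\max\{t_j,|a(u_j)a(u_j')|\}$. Since $C$ is scale
invariant, the triples at $(a(u_j),s_j)$ and at $(a(u_j'),s_j)$ both converge to
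$C$. So at this scale $a(u_j')$ approaches the axis through $a(u_j)$, and
$|a(u_j)a(u_j')|=|u_j-u_j'|+o(s_j)$. It follows that $s_j=O(t_j)$ and
\begin{equation}\label{eq_axis}
|a(u_j)\,a(u_j')|=|u_j-u_j'|+o(t_j).
\end{equation}
The choice $t_j=|u_j-u_j'|+\tau(u_j)$ proves the second inequality in (1), and
hence \eqref{eq_near}.

\medskip
To prove (2), we need a reference map against which local trivializations can be
compared. Let $q$ denote the approximation from a large ball of $C$ to $X_i$. For
$\si\in\Si$ and $0<s\leq1$, let $H(u,s\si)$ be the image of $q(u,\si)$ under the
contraction towards $a(u)$ with ratio $s$. Put
\[\Omega=\{(u,t):|u|<2,\ \tau(u)<t<\tfrac12\}.\]
For $w=(u,t)\in\Omega$, let $B_w=B_{t/10}(w)$, and let $C_w\subset C$ be the
preimage of $B_w$ under $(u,v)\mapsto(u,|v|)$.

\medskip\noindent{\bf Sublemma.}
The space $\Si$ is a Lipschitz manifold. For every $\delta$ there are $\eps$ and
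$L$ such that the following holds for large $i$, all $\eps$-cores and all
$w=(u,t)\in\Omega$. There is an $L$-embedding $\phi_w$ over $\R^{k+1}$ of $C_w$
onto $(F_i,\rho)^{-1}(B_w)$, and for $z,z'\in C_w$,
\[|\phi_w(z)\,H(z)|\leq\delta t,\qquad|zz'|\leq|H(z)\,H(z')|+\delta t.\]

Take a sequence of cores as above and points $w_j=(u_j,t_j)$. It suffices to find
such maps, with one $L$, along a subsequence. The triples at $(a(u_j),t_j)$
converge to $C$. By Lemma~\ref{lem_blow}, the contractions towards $a(u_j)$ with
ratio $t_j$ induce in the limit a map realizing $(K,o)\succeq(K,o)$. This map is
an isometry. We identify the limit with $C$ so that it is the identity.

We claim that the rescaled maps $H$ then converge to the identity, uniformly on
$\{|u|\leq1,\ \frac12\leq|v|\leq2\}$. Let $(u_j'-u_j)/t_j\to u$, $s_j\to s$ and
$\si_j\to\si$, and put
\[y_j=H(u_j,t_js_j\si_j),\qquad y_j'=H(u_j',t_js_j\si_j).\]
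By our identification, $y_j$ converges to $(0,s\si)$ at scale $t_j$. The distance
between two geodesics of bounded length is convex up to a factor $1+o(1)$. Hence
\eqref{eq_axis} gives $|y_jy_j'|\leq|u_j-u_j'|+o(t_j)$. Since $F$ is
$o(1)$-affine, $F(y_j')=u_j'+o(t_j)$. So any limit of $y_j'$ lies over $u$, at
distance at most $|u|$ from $(0,s\si)$. It equals $(u,s\si)$, as claimed.

At scale $t_j$, the cores subconverge by \eqref{eq_axis} to a subset of the axis
containing $\bar B_2(0)$. By Lemma~\ref{lem_ext} and $(T_{m-1})$, the maps
$(F,\rho)$ strain with good cones on $\{|u|<2,\ v\neq o\}$. Lemma~\ref{lem_glue}
shows that the fiber $\Si$ is a Lipschitz manifold. It also provides
$L$-embeddings of $\{|u|<1,\ \frac12<|v|<2\}$ over $\R^{k+1}$ which converge to
the inclusion. By \eqref{eq_near} and (E1), they eventually cover all fibers over
$B_{w_j}$. This proves the sublemma.

\medskip
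If $\phi_w(z)=\phi_{w'}(z')$, then $t'\leq2t$, and the sublemma gives
$|zz'|\leq4\delta t$. The rescaled set $t^{-1}C_w$ is uniformly bilipschitz
equivalent to $t^{-1}B_w\times\Si$. Under this identification, the transition
maps are $10\delta$-small, uniformly bilipschitz families of homeomorphisms of
$\Si$. We choose $\delta$ according to Lemma~\ref{lem_patch}(a), which does not
involve $L$. That lemma, with $\mu=t/10$, yields $\Psi$.
\end{proof}

\subsection{Isotopies which lower a distance function}
Let $Y$ be a Lipschitz manifold of dimension $l\leq m$. We consider the following
functions $b$, each with an open \emph{domain}. If $Y$ is CAT(0), then $b$ is a
Busemann function with domain $Y$, or $b=d_p$ with domain $Y\setminus\{p\}$. If
$Y$ is compact and CAT(1), then $b=d_p$ with domain $\{0<b<\pi/2\}$.

At a point $z$ of the domain, the first variation formula reads
$D_zb(v)=-|v|\cos\angle(v,\xi)$, where $\xi$ is the direction of descent. Blow-up
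limits of $b$ along points converging to $z$ are Busemann functions. Indeed, they
are $1$-Lipschitz and decrease with unit speed along asymptotic rays starting at
all points.

An \emph{isotopy} will be a compactly supported bilipschitz family of
homeomorphisms $h_t$ of $Y$ with $h_0=\id$. For $0<\lambda\leq1$, we call it a
\emph{$(\lambda,\eps)$-isotopy} if
\[b(h_s(y))-b(h_t(y))\geq\lambda\,|h_s(y)\,h_t(y)|-\eps
\qquad\text{for all }y\text{ and }s\leq t.\]
Under concatenation the errors $\eps$ add up. A point $z$ is
\emph{$\lambda$-movable} if for every neighborhood $W$ of $z$ there are a
neighborhood $V$ of $z$ and $\alpha>0$ with the following property. For every
$\eps>0$, some $(\lambda,\eps)$-isotopy supported in $W$ lowers $b$ by at least
$\alpha$ at all points of $V$.

\begin{lem}\label{lem_iter}
Let $A$ be a compact set of $\lambda$-movable points. For every $\eps>0$ there is
a $(\lambda,\eps)$-isotopy, supported in a given neighborhood of $A$, no track of
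which stays in $A$.
\end{lem}

\begin{proof}
Cover $A$ by finitely many sets $V_j$ as in the definition, with constants
$\alpha_j$. Choose $r>0$ such that every $r$-ball centered in $A$ lies in some
$V_j$. Concatenate the corresponding isotopies, with very small errors. A point of
$A$ either is still in its set $V_j$ when the $j$-th isotopy starts, or has moved
by at least $r$. So $b$ drops by at least $\frac12\min_j\{\alpha_j,\lambda r\}$ on
$A$. Since $b$ is bounded on $A$, a number of repetitions independent of the
errors suffices.
\end{proof}

\begin{prop}\label{prop_move}
There is $\lambda=\lambda(l,N)>0$ such that every point of the domain with an
$N$-doubling neighborhood is $\lambda$-movable.
\end{prop}

We first note a consequence, which is part of the induction.

\begin{cor}\label{cor_engulf}
Let $b=d_p$ and $0<r<R$, with $R<\pi/2$ in the CAT(1) case. Then some bilipschitz
homeomorphism, compactly supported in the domain, sends $\bar B_R(p)$ into
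$B_r(p)$.
\end{cor}

\begin{proof}
Take $R'$ slightly larger than $R$. Apply Lemma~\ref{lem_iter} to
$\{r/2\leq b\leq R'\}$, with $\eps<\min\{r/2,R'-R\}$. A track starting in
$\bar B_R(p)$ cannot reach the level $R'$. So it meets $B_{r/2}(p)$ and ends in
$B_r(p)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_move}]
We argue by induction on $l\geq1$. Put $\lambda'=\lambda(l-1,N)$, with
$\lambda'=1$ for $l=1$, and $\lambda_1=\lambda'/4$. Fix a point $z$ as in the
statement.

\medskip\noindent{\bf Step 1: the extended map $(d_z,b)$.}
We claim that for every $\eps_1>0$ there is $c>0$ with the following property. If
$0<|zy|<c$ and $0<s\leq c|zy|$, then some $(\lambda_1,\eps_1s)$-isotopy supported
in $B_{9s}(y)$ lowers $b$ by at least $\lambda_1s$ on $B_{2s}(y)$.

Suppose that this fails for $y_j\to z$ and $s_j$ with $s_j/|zy_j|\to0$. At scale
$|zy_j|$, the space converges to $T_zY$. By Lemma~\ref{lem_ext} with $k=0$, the
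function $d_z$ strains at the limit of the points $y_j$. So, at suitable
intermediate scales, the triples defined by $d_z$ at $y_j$ converge. By
Lemma~\ref{lem_blow}, the triples at $(y_j,s_j)$ subconverge to a product
$\R\times Y'$. Lemma~\ref{lem_easy} and $(T_{l-1})$ allow us to apply
Lemma~\ref{lem_glue}. Thus $Y'$ is an $N$-doubling CAT(0) Lipschitz
$(l-1)$-manifold, and we have bilipschitz embeddings $\phi_j$ of the ball
$B_{10}\subset\R\times Y'$ into $s_j^{-1}Y$, converging to the inclusion.

The function $b$ subconverges to a Busemann function on the product. It has the
form $\beta_1u+\beta_2b'(v)$, where $\beta_1^2+\beta_2^2=1$, $\beta_2\geq0$, and
$b'$ is a Busemann function on $Y'$ unless $\beta_2=0$.

If $|\beta_1|\geq\frac12$, we move points along the lines $\R\times\{v\}$ in the
descending direction. The displacement is a $\frac12$-Lipschitz function, equal to
$1$ on $B_3$ and supported in $\bar B_5$.

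Otherwise $\beta_2\geq\frac12$. By induction and Lemma~\ref{lem_iter}, there is a
$(\lambda',\eps)$-isotopy $h_t$ for $b'$, supported in $B_6\subset Y'$, with no
track staying in $\bar B_5$. We use $(u,v)\mapsto(u,h_{t\chi(u)}(v))$, where the
cutoff function $\chi$ equals $1$ on $[-3,3]$ and vanishes outside $[-4,4]$.

In both cases, for arbitrarily small $\eps$, we get a $(\lambda_1,\eps)$-isotopy
supported in $B_8$ which lowers the limit function by at least $2\lambda_1$ on
$B_3$. Conjugating with $\phi_j$, we reach a contradiction for large $j$.

\medskip\noindent{\bf Step 2: the punctured neighborhood.}
There is $N_1=N_1(N)$ such that every $s$-separated set near $z$ splits into $N_1$
classes which are $18s$-separated. Apply Step 1 with $\eps_1=\lambda_1/2N_1$, and
put $D=18N_1$ and $\lambda=\lambda_1/2D$. We show that all $z'\neq z$ near $z$ are
$\lambda$-movable.

Fix a small $r$, and let $s\ll r$ and $A\subset\bar B_r(z')$. Choose a maximal
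$s$-separated subset of $A$. Apply the isotopies of Step 1 at its points, one
class after another. The resulting isotopy is supported in $B_{9s}(A)$, and its
tracks have diameter at most $Ds$. It lowers $b$ by at least $\lambda_1s/2$ on $A$.
Indeed, a point within $s$ of a chosen point $y$ either is in $B_{2s}(y)$ when the
class of $y$ is treated, or has moved by at least $s$.

Perform this construction successively for the balls
$A_j=\bar B_{r-2jDs}(z')$, $0\leq j<\lfloor r/4Ds\rfloor$. A point lying outside
$A_j$ at the beginning of stage $j$ ends that stage outside the supports of all
later stages. So a track consists of stages which each lower $b$ by at least
$\lambda Ds$, followed by at most one further non-constant stage. Hence we have a
$(\lambda,6Ds)$-isotopy supported in $B_{2r}(z')$. Tracks starting in
$B_{r/4}(z')$ stay in all $A_j$, so $b$ drops along them by at least
$\lambda r/5$. As $s$ is arbitrarily small, $z'$ is $\lambda$-movable.

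\medskip\noindent{\bf Step 3: the hemisphere.}
Normalize $b(z)=0$. We construct isotopies $g_t$, supported in arbitrarily small
balls around $z$, such that
\begin{equation}\label{eq_vertex}
b(y)\leq-\lambda|zy|\quad\Longrightarrow\quad b(g_1(y))<0.
\end{equation}

By Lemma~\ref{lem_easy} and \eqref{eq_lip}, $\Si_zY$ is a Lipschitz manifold and a
homotopy sphere. Consider the hemisphere $W=B_{\pi/2}(\xi)$ and its compact subset
$P=\{\cos d_\xi\geq\lambda\}$. Take $J$, $W'$ and $O$ from Lemma~\ref{lem_cone}.
By Corollary~\ref{cor_engulf} in dimension $l-1$, a bilipschitz homeomorphism
supported in $W$ sends $P$ into $W'$. (For $l=1$ we have $P=W=\{\xi\}$.) After
composing $J$ with the cone over this homeomorphism,
\[J(C(P))\subset O\subset J(C(W)).\]
A translation of $\R^l$ along the axis of $O$, cut off as in Step 1, moves $O$ into
$O\setminus\{0\}$. So we have an isotopy of $T_zY$ which moves
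$C(P)=\{D_zb\leq-\lambda|\cdot|\}$ into $C(W)\setminus\{o\}=\{D_zb<0\}$.

The rescalings $\chi_j$ of a bilipschitz chart of $Y$ at $z$ subconverge to a
chart $\chi$ of $T_zY$. The maps $\chi_j^{-1}\chi$ converge to the identity.
Conjugating our isotopy with them, we obtain \eqref{eq_vertex} for large $j$: near
the support it follows by compactness, and elsewhere it is trivial.

\medskip\noindent{\bf Step 4: the center.}
Choose $r$ so small that $B_{3r}(z)\setminus\{z\}$ consists of $\lambda$-movable
points, and let $\eps\ll\lambda r$. Take $g$ from Step 3 supported in $B_\eps(z)$.
It is a $(\lambda,4\eps)$-isotopy. By compactness, there is $0<\delta<\eps$ such
that, for $y\in\bar B_{2r}(z)$,
\[b(y)\leq-\lambda|zy|+3\delta\quad\Longrightarrow\quad b(g_1(y))\leq-3\delta.\]
Lemma~\ref{lem_iter} gives a $(\lambda,\delta)$-isotopy $h$ supported in
$B_{3r}(z)$ with no track staying in $\bar B_{2r}(z)\setminus B_\delta(z)$. The
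concatenation of $h$, $g$ and $h$ is a $(\lambda,6\eps)$-isotopy.

Suppose that one of its tracks stays in $\bar B_{2r}(z)$. Its first part meets
$B_\delta(z)$, and hence ends at a point $y$ with
$b(y)\leq-\lambda|zy|+3\delta$. After the second part, $b\leq-3\delta$. Along the
third part, $b\leq-2\delta$, so this part misses $B_\delta(z)$. That contradicts
the choice of $h$.

Thus all tracks leave $\bar B_{2r}(z)$, and $b$ drops by at least
$\lambda r-12\eps$ on $B_r(z)$. So $z$ is $\lambda$-movable.
\end{proof}

\subsection{Conical ends}
It remains to turn Corollary~\ref{cor_engulf} into a cone structure.

\begin{proof}[Proof of Proposition~\ref{prop_fill}]
Fix $p\in Y$ and a bilipschitz chart centered at $p$. Denote by $N_t$, $t\leq2$,
the Euclidean balls in this chart. Choose $R>2$ with $N_2\subset\{\rho<R\}$. By
Corollary~\ref{cor_engulf}, some bilipschitz homeomorphism $g$ sends
$\{\rho\leq2R\}$ into $N_1$. It is the identity on some $N_\theta$, $0<\theta<1$,
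and outside some set $\{\rho<R'\}$, $R'>2R$.

Let $f$ be a bilipschitz homeomorphism supported in $N_2$ which is the dilation by
$\theta$ on $N_1$. Let $h$ be the identity on $\{\rho\leq R\}$ and radial in the
coordinates $e$. We let it change the radius by a piecewise linear homeomorphism
which decreases all $t>R$, sends $R'$ below $2R$, and equals $\theta t$ for large
$t$.

The homeomorphism $\gamma=fgh$ is the dilation by $\theta$ on $N_\theta$, and also,
in the coordinates $e$, outside a compact set. Its iterates move every compact set
into $\{\rho\leq R'\}$, and then into $N_\theta$. So they converge to the constant
map $p$, uniformly on compact sets.

For $v\neq o$, the point
\[\Theta(v)=\gamma^j\big(e(\theta^{-j}v)\big)\]
does not depend on $j$ once $j$ is large. This defines a locally bilipschitz open
embedding $K\setminus\{o\}\to Y\setminus\{p\}$, equal to $e$ for large $|v|$. It is
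onto, since the backward orbit of any point other than $p$ leaves all compact
sets. Finally, $\Theta(\theta v)=\gamma(\Theta(v))$. So, near $o$ and in the chart
at $p$, the map $\Theta$ commutes with the dilation by $\theta$. Hence it is
uniformly locally bilipschitz there. By (E2), setting $\Theta(o)=p$ completes the
proof.
\end{proof}

\end{document}
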